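\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\EE}{\mathbf E}

\title{Non-linear trapping for the critical wave equation outside a non-trapping obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Outside a star-shaped obstacle in $\R^3$, the time integral of the local energy of a defocusing quintic wave is at most a constant times its energy. For linear waves this estimate extends to every non-trapping obstacle. We prove that for non-linear waves it does not. We construct a smooth non-trapping obstacle outside which real solutions keep almost all of their energy in a fixed ball for an arbitrarily long time. The construction also shows that the geometric control condition gives no uniform decay rate for the damped quintic equation. Our main tool is a resonant collision, triggered by a wave of negligible energy, in which two pulses deflect each other almost completely.
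\end{abstract}

\maketitle

\section{Introduction}

Let $V\subset\R^3$ be a compact obstacle with smooth boundary and let $\Omega=\R^3\setminus V$. We study real solutions of the energy critical equation
\begin{equation}\label{nlw}
\Box u+u^5=0\quad\text{in }\R\times\Omega,\qquad u|_{\R\times\partial\Omega}=0,\qquad \Box=\partial_t^2-\Delta .
\end{equation}
Their conserved energy and their local energy are
$$E(u)=\int_\Omega e(u)\,dx,\qquad E_{loc}(u;t)=\int_{\Omega\cap\{|x|<2\}}e(u)(t,x)\,dx,\qquad e(u)=\frac{|\nabla_{t,x}u|^2}{2}+\frac{u^6}{6}.$$

Global existence is due to Grillakis \cite{G} and Shatah and Struwe \cite{ShS} in $\R^3$, to Smith and Sogge \cite{SS} outside a strictly convex obstacle, and to Burq, Lebeau and Planchon \cite{BLP} in general domains. Scattering was proved in $\R^3$ by Bahouri, Shatah and G\'erard \cite{BS,BG}, and outside star-shaped obstacles by Blair, Smith and Sogge \cite{BSS}. Abou Shakra \cite{AS} extended it to a class of illuminated obstacles. Lafontaine and Laurent \cite{LL} recently treated certain weakly trapping geometries by concentration-compactness. They conjecture that local energy decay and scattering hold outside every non-trapping obstacle.

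Behind these results lies the method of multipliers. Its basic consequence is the estimate of Morawetz \cite{M},
\begin{equation}\label{mor}
\int_0^\infty E_{loc}(u;t)\,dt\le C\,E(u),
\end{equation}
with $C$ independent of the solution. It holds in $\R^3$ and outside star-shaped obstacles, since the boundary term and the non-linear term both have a good sign. For the linear equation the geometric assumption was weakened by Strauss \cite{St}, who used expansive vector fields, and then by Morawetz, Ralston and Strauss \cite{MRS}, who used pseudo-differential multipliers. With the propagation theorem of Melrose and Sj\"ostrand \cite{MS}, one obtains the linear version of \eqref{mor} for all non-trapping obstacles (see \cite{HMSSZ}). Ralston \cite{R} showed that trapped rays are an obstruction.

As is pointed out in \cite{AS}, the microlocal argument does not carry over to \eqref{nlw} in any evident way. This leaves a basic question: is non-trapping still the right condition for \eqref{mor} when the equation is non-linear?

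The same question arises for the damped equation
\begin{equation}\label{damped}
Pu+u^5=0,\qquad u|_{\R\times\partial\Omega}=0,\qquad P=\Box+a(x)\partial_t+m .
\end{equation}
Here $m\ge0$ is a constant, $a\ge0$ is smooth and bounded with all its derivatives, and $e(u)$ includes the term $mu^2/2$. We write $E(u;t)$ for the energy at time $t$. The analogue of non-trapping is the geometric control condition \cite{BLR}: every ray meets the damped region within a fixed time. Using multipliers, Zuazua \cite{Z} obtained decay rates independent of the size of the solution, for suitable non-linearities of at most cubic growth. The microlocal results of Dehman, Lebeau and Zuazua \cite{DLZ} and of Joly and Laurent \cite{JL} reach subquintic powers and, in \cite{JL}, general geometries. Their constants depend on a bound for the energy.

We show that for the critical equation the answer is negative in both settings. A defocusing non-linearity can trap energy where there is no trapped ray.

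\begin{theorem}\label{main}
There is a compact, connected, non-trapping obstacle $V\subset\R^3$ with smooth boundary and with the following property. For every $T>0$ and $\epsilon>0$ there are real solutions $u$ of \eqref{nlw}, with data in $C_c^\infty(\Omega)$ and with arbitrarily large energy, such that
\begin{equation}\label{trap}
E_{loc}(u;t)\ge(1-\epsilon)\,E(u;0)\qquad\text{for all }0\le t\le T .
\end{equation}
If $a=0$ for $|x|\le2$, then \eqref{damped} also has strong solutions on $[0,T]$ of arbitrarily large energy that satisfy \eqref{trap}.
\end{theorem}

A strong solution is one in $C([0,T];H^2\cap H^1_0)\cap C^1([0,T];H_0^1)$.

\begin{rem}
Two pulses carry nearly all the energy. They collide, leave in two new directions, hit two flat pieces of $\partial V$ at normal incidence, and return to collide again. Without the collisions they would escape. Each collision needs two small seed pulses. It is switched on by a thin wave of much lower frequency, which we call the pump, and which also suppresses the harmonics of the pulses.
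\end{rem}

\begin{rem}
Theorem \ref{main} does not decide the scattering conjecture of \cite{LL}, because the energy that we need grows with $T$. It shows that the conjecture cannot follow from an estimate like \eqref{mor}. Note also that the seeds and the pumps, which carry a small fraction of the energy, start at distances up to about $T$ from the obstacle.
\end{rem}

\begin{corollary}\label{cor}
Let $V$ be the obstacle of Theorem \ref{main}.

(i) Estimate \eqref{mor} is false. So is every estimate for \eqref{nlw} of the form
$$\int_0^TE_{loc}(u;t)\,dt\le C(T)E(u)+F(E(u),T)$$
in which $C(T)=o(T)$ as $T\to\infty$, and $F(E,T)=o(E)$ as $E\to\infty$ for each $T$.

(ii) There is a damping $a$, equal to $1$ outside a ball and satisfying the geometric control condition, such that for every $m\ge 0$ and every $T>0$ the non-zero strong solutions of \eqref{damped} satisfy
$$\sup_u\ E(u;T)/E(u;0)=1 .$$
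\end{corollary}

Several ingredients of the proof are classical. Interacting waves are known to produce weak waves in new directions \cite{RR,KLU}. Resonant geometric optics, and its expansions to all orders under a small divisor condition, come from \cite{HMR,JMR}. Four-wave mixing goes back to \cite{ABDP}, and the orbit of Lemma \ref{ode} is a two-frequency version of the slider solution of \cite{CKSTT}. To our knowledge, the obstacle and the use of a pump to obtain repeated, almost complete deflections are new.

\section{The geometry of the obstacle}

Let $\n$ be the unit normal to $\partial V$ pointing into $\Omega$.

\begin{definition}
A ray is a Lipschitz curve $x(t)$ in $\overline\Omega$ such that $|\dot x|=1$ almost everywhere and $\ddot x=\mu\,\n(x)$, where $\mu\ge0$ is a locally finite measure carried by $\{t:x(t)\in\partial V\}$. The obstacle is non-trapping if, for every ball, the rays contained in that ball have bounded length.
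\end{definition}

These curves include all the generalized rays of \cite{MS}, whether reflected, grazing or gliding.

We write $x=(y,z)$ with $y\in\R^2$, and identify $y$ with $(y,0)$. Let
$$\omega_1=\tfrac13(\sqrt5,2),\quad \omega_2=\tfrac15(\sqrt{21},-2),\quad \omega_3=\tfrac13(\sqrt5,-2),\quad \omega_4=\tfrac15(\sqrt{21},2),$$
and let $\omega_{j+4}$ be the image of $\omega_j$ under $y_1\mapsto-y_1$. These are eight distinct unit vectors. Put $\alpha_j=3$ for odd $j$ and $\alpha_j=5$ for even $j$. Then
\begin{equation}\label{res}
\alpha_1(1,\omega_1)+\alpha_2(1,\omega_2)=\alpha_3(1,\omega_3)+\alpha_4(1,\omega_4),
\end{equation}
and likewise for the indices $5,6,7,8$. Define $j^*$ by $\omega_{j^*}=-\omega_j$, so that $3^*=5$, $4^*=6$, $7^*=1$ and $8^*=2$. We call $1,2,5,6$ \emph{incoming} and $3,4,7,8$ \emph{outgoing}.

\begin{lemma}\label{obstacle}
There is a smooth, compact, connected, non-trapping obstacle $V$ such that:

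(a) $V$ meets neither the $z$-axis nor the half-lines $\R_+\omega_j$ with $j$ incoming;

(b) for $j$ outgoing, the segment $[0,\omega_j]$ meets $V$ only at $\omega_j$, and near this point $V$ coincides with $\{y\cdot\omega_j\ge1\}$.
\end{lemma}

\begin{proof}
No $\omega_j$ lies on the line $y_1=0$. So there is a smooth compact domain $D\subset\R^2$, strictly star-shaped about $y_*=(0,\frac12)$, that contains the four outgoing $\omega_j$ in its interior and does not contain $0$. Write $D=\{b\ge0\}$, with $b<\frac14$ smooth and $db\ne0$ where $b=0$. We start from the lens $\{(z+1)^2\le b(y)\}$.

Let $r>0$ be small. For each outgoing $j$ we raise a hill on the lens, above the disc $|y-\omega_j|<5r$. Take polar coordinates $(\varrho,\vartheta)$ about $(1+r)\omega_j$, with $\vartheta=0$ pointing to the origin. For $|z|\le r$ the hill is
$$\varrho\le R_0(\vartheta)-\int_0^z\psi(\vartheta,z')\,dz' .$$
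Here $r\le R_0\le2r$, and $R_0=r/\cos\vartheta$ near $\vartheta=0$. The function $\psi\ge0$ is smooth and small, and vanishes exactly on a small closed disc centred at $(0,0)$. This disc gives a flat vertical piece of boundary around $\omega_j$, which we call a \emph{mirror}. Elsewhere the surface has $\n_z>0$, so it is locally a graph over the $y$-plane. We continue it as a smooth graph, closing it at the top and joining it to the lens at the bottom. Finally we make $V$ symmetric about $z=-1$.

For small $r$, (a) and (b) hold. Moreover $(z+1)\n_z\ge0$ on $\partial V$. Equality holds only on the rim $\partial D\times\{-1\}$, on the mirrors, and on their symmetric copies.

Suppose that a ball contains arbitrarily long rays. Testing $\ddot x=\mu\n$ against an extension of $\n$ bounds the mass of $\mu$ on unit intervals. The velocities therefore have locally bounded variation, and Helly's theorem yields a bounded ray defined on all of $\R$. Along it,
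$$\tfrac12\,\partial_t^2(z+1)^2=\dot z^2+\mu\,(z+1)\n_z\ge0 .$$
A bounded convex function on $\R$ is constant. Hence $z$ is constant and $\mu\,(z+1)\n_z=0$. If $z=-1$, then $\frac12\partial_t^2|y-y_*|^2\ge1$ because $D$ is star-shaped, which is impossible.

Otherwise, up to symmetry, $\mu$ is carried by the mirrors. Near a mirror the tangential velocity is constant, and the normal velocity is monotone with constant modulus. So the ray is a broken line with infinitely many specular reflections on the mirrors. Now
$$\omega_3\cdot\omega_4=\omega_7\cdot\omega_8=\tfrac{\sqrt{105}-4}{15},\quad \omega_3\cdot\omega_8=\omega_4\cdot\omega_7=-\tfrac{\sqrt{105}+4}{15},\quad \omega_3\cdot\omega_7=-\tfrac19,\quad\omega_4\cdot\omega_8=-\tfrac{17}{25}.$$
Thus the three chords from any one of these four points to the others have different lengths, and none is a diameter. Reflection in the unit circle preserves the length of a chord. For small $r$, three consecutive reflections on mirrors are therefore impossible.
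\end{proof}

\begin{rem}
We have $\sum\alpha_j\omega_j=0$, the sum being over outgoing $j$. If a vector field $X$ satisfies $X\cdot\n\ge0$, then $\sum\alpha_j\,\omega_j\cdot(X(\omega_j)-X(0))\le0$, so $X$ is not strictly expansive. Thus $V$ is non-trapping but lies outside the class of \cite{St}; compare the discussion of the two conditions in \cite{MRS}.
\end{rem}

\subsection{The tubes}

From now on $T$ is a fixed even integer, which is no loss of generality, and $-\frac1{10}\le t\le T+\frac1{10}$. Put
$$s=t+z,\qquad s_n=2n+\tfrac12\quad(0\le n\le T/2).$$
The $n$-th collision will take place near $x=0$, at $s=s_n$. It involves the indices $J_n=\{1,2,3,4\}$ if $n$ is even, and $J_n=\{5,6,7,8\}$ if $n$ is odd.

For $j\in J_n$ let $Y_{n,j}=y-(s-s_n)\omega_j$. Given a large constant $C_0$ and then a small $\rho>0$, define the tube $\Gamma_{n,j}$ by
\begin{equation}\label{tube}
|z|\le2\rho,\qquad |(\omega_i-\omega_j)\wedge Y_{n,j}|\le C_0^{\,n+1}\rho\quad\text{for all }i\in J_n,
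\end{equation}
together with $y\cdot\omega_j\ge-1$ if $j$ is incoming and $y\cdot\omega_j\le1$ if $j$ is outgoing. An incoming tube thus starts on a mirror, and an outgoing tube ends on one. The cross-sections are bounded, since three points of a circle are never collinear. Let $\Gamma_j=\bigcup_n\Gamma_{n,j}$.

The pump has $N$ further indices $j=9,\dots,8+N$, with distinct directions $\omega_j\in S^2$ close to $(0,0,-1)$. Fix $r_0<\frac1{10}$ such that the cylinder $|y|\le3r_0$ misses $V$. For $j>8$, let $\Gamma_j$ be the union of the lines of velocity $\omega_j$ that meet one of the sets $\{t=0,\ |y|\le2r_0,\ |z-s_n|\le\rho\}$. We always take these directions so close to the vertical that
$$\Gamma_j\subset\bigcup_n\{|y|\le3r_0,\ |s-s_n|\le2\rho\}.$$
We say that $j$ is \emph{active} at $(t,x)$ if $(t,x)\in\Gamma_j$.

\begin{lemma}\label{tubes}
If $C_0$ is large and $\rho$ is small, the following hold.

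(i) The tubes lie in $\R\times\overline\Omega$. They meet the boundary only on the mirrors, and not near $t=0$. If $j$ is outgoing and active at a point of its mirror, then $j^*$ is active there.

(ii) The set of indices active at a point is contained in a pair $\{j,j^*\}$ or in a set $J_n\cup\{9,\dots,8+N\}$.

(iii) If three indices of $J_n$ are active at a point, then so is the fourth.
\end{lemma}

\begin{proof}
The first part of (i) follows from Lemma \ref{obstacle}. On the mirror $y\cdot\omega_j=1$ we have $|Y_{n+1,j^*}|=|Y_{n,j}|$, which gives the rest of (i) for large $C_0$.

The axes of the tubes $\Gamma_{n,j}$ run along four lines through the origin, and the axis of $\Gamma_{n,j}$ passes the origin at time $s_n$. Two axes with different $n$ can thus meet only if they have opposite directions, and then only at distance at least $1$ from the origin. This gives (ii) for small $\rho$.

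In (iii), the three tubes therefore belong to the same collision, and the point is near the origin. Since $Y_{n,j}-Y_{n,i}$ is parallel to $\omega_i-\omega_j$, the inequality in \eqref{tube} is symmetric in $i$ and $j$. So any three of the four tubes impose all six inequalities.
\end{proof}

We fix $C_0$ and $\rho$ accordingly. We may also assume that \eqref{tube} holds whenever $|Y_{n,j}|,|z|\le2\rho$, and that $|y|<r_0$ on $\Gamma_{n,j}\cap\{|s-s_n|\le2\rho\}$.

\subsection{The phases}

Let $\nu$ be an odd positive integer. Put $\nu_j=\nu\alpha_j$ for $j\le8$ and $\nu_j=1$ for $j>8$, and let
$$\varphi_j=\nu_j(t-\omega_j\cdot x),\qquad L_j=\partial_t+\omega_j\cdot\nabla .$$
By \eqref{res}, every multiple of $\varphi=(\varphi_j)$ takes its values in the torus
$$\TT=\{\theta\in(\R/2\pi\Z)^{8+N}:\ \theta_1+\theta_2=\theta_3+\theta_4,\ \ \theta_5+\theta_6=\theta_7+\theta_8\}.$$
The characters $e^{ik\cdot\theta}$ of $\TT$ are indexed by $k\in\Z^{8+N}$, modulo $\e_1+\e_2-\e_3-\e_4$ and $\e_5+\e_6-\e_7-\e_8$. We write
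$$k\cdot\varphi=\tau_kt-\xi_k\cdot x,\qquad Q(k)=\tau_k^2-|\xi_k|^2 .$$
A mode $k$ is \emph{pure} if it is a multiple of some $\e_j$, in which case $Q(k)=0$. It is \emph{admissible} if it has a representative supported in one of the sets of Lemma \ref{tubes}(ii). It is \emph{odd} if $\sum k_j$ is odd. Since every $\nu_j$ is odd, $\tau_k$ is then an odd integer.

\begin{lemma}\label{dioph}
Fix $\nu$ and $N$. For almost every choice of the pump directions there are $c,C>0$ such that $|Q(k)|\ge c|k|^{-C}$ for all admissible modes $k$ that are not pure.
\end{lemma}

\begin{proof}
If $k$ is supported in $\{j,j^*\}$, then $Q(k)=4\nu_j^2k_jk_{j^*}$, and the claim is clear.

Let $k$ be supported in $\{1,2,3,4\}$; the case of $\{5,6,7,8\}$ is symmetric. Its class is determined by $p_1=k_1+k_3$, $p_2=k_2+k_4$ and $p_3=k_1-k_2-k_3+k_4$. We have
$$\xi_k=\nu(\sqrt5\,p_1+\sqrt{21}\,p_2,\ 2p_3,\ 0),\qquad \nu^{-2}Q(k)=4(p_1^2+p_2^2-p_3^2)+(30-2\sqrt{105})\,p_1p_2 .$$
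Thus $Q(k)=0$ only if $p_1p_2=0$ and $p_3=\pm(p_1+p_2)$, that is, only if $k$ is pure. Since $\sqrt{105}$ is a quadratic irrational, we have $|Q(k)|\ge c|k|^{-2}$ otherwise. For the same reason $|\xi_k|\ge c|k|^{-1}$ if $k\ne0$.

Finally let $k=k'+\sum_{j>8}k_j\e_j$, with $k'$ supported in $J_n$ and some $k_j\neq0$. Then
$$Q(k)=Q(k')+2\sum_{j>8}k_j(\tau_{k'}-\omega_j\cdot\xi_{k'})+2\sum_{8<i<j}k_ik_j(1-\omega_i\cdot\omega_j).$$
As a function on $(S^2)^N$, this is a combination of the following linearly independent functions: $1$, the coordinates of the $\omega_j$, and the products $\omega_i\cdot\omega_j$. If $k$ is not pure, then either two of the $k_j$ are non-zero or $k'\ne0$. In both cases some coefficient has modulus at least $c|k|^{-1}$.

On the unit sphere of a finite dimensional space of real analytic functions, the measure of $\{|F|<\delta\}$ is $O(\delta^{c'})$ for some $c'>0$, uniformly in $F$. So for large $C$ the measures of the sets $\{|Q(k)|<|k|^{-C}\}$ are summable in $k$, and each set $\{Q(k)=0\}$ has measure zero. The Borel--Cantelli lemma concludes the proof.
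\end{proof}

\section{Proof of the trapping of the energy (Theorem \ref{main})}

We treat \eqref{damped}, with $a=0$ for $|x|\le2$. This includes \eqref{nlw}. With $u=\lambda^{1/4}U$ the equation becomes
\begin{equation}\label{scaled}
PU+\lambda U^5=0,\qquad U|_{\R\times\partial\Omega}=0 .
\end{equation}
We look for a solution close to $U_0(t,x,\lambda\varphi)$ as $\lambda\to\infty$, where
$$U_0(t,x,\theta)=\sum_jv_j(t,x,\theta_j).$$
Each $v_j$ is real, has only odd harmonics in $\theta_j$, and is supported in $\Gamma_j$.

Let $\langle\cdot\rangle$ be the mean over $\TT$. Let $\EE_j$ be the projection onto the modes $l\e_j$, $l\in\Z$. Let $\|\cdot\|_{\mathcal A}$ be the sum of the moduli of the Fourier coefficients on $\TT$; this is an algebra norm. The profile equations are
\begin{equation}\label{profile}
\nu_j(2L_j+a)\partial_\theta v_j+\EE_j(U_0^5)=0,\qquad v_{j^*}=-v_j\ \text{ on the mirror at }\omega_j\quad(j\text{ outgoing}).
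\end{equation}

Let us check that this system is compatible with the supports. Say that a function $F(t,x,\theta)$ has property (S) if its Fourier coefficient $F_k(t,x)$ vanishes unless $k$ has a representative supported in the indices active at $(t,x)$. Products preserve (S). So do derivatives, since the tubes are closed. A representative of $l\e_j$, $l\ne0$, that does not involve $j$ must involve the three other indices of its collision. By Lemma \ref{tubes}(iii), if $F$ has property (S) and only odd modes, then $\EE_jF$ is supported in $\Gamma_j$.

On odd harmonics, $\partial_\theta^{-1}$ is bounded in $\mathcal A$. We can therefore solve \eqref{profile} by Picard iteration, integrating along the lines of $\Gamma_j$ from $t=0$ or from a mirror. By Lemma \ref{tubes}(i) and the previous paragraph, the iterates stay supported in the tubes. The solution continues as long as $\sup_x\|v_j\|_{\mathcal A}$ stays bounded for all $j$. It is smooth if the data are smooth, because its derivatives solve linear systems of the same kind, the normal derivatives at a mirror being given by the equations.

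For $O\subset\Omega$ put
$$\mathcal E(t,O)=\sum_j\nu_j^2\int_O\langle(\partial_\theta v_j)^2\rangle(t,x)\,dx .$$
Theorem \ref{main} is a consequence of the following two propositions.

\begin{proposition}\label{exchange}
For every $\epsilon>0$ there are $\nu$, $N$, pump directions as in Lemma \ref{dioph}, and a smooth solution of \eqref{profile} on a neighbourhood of $[0,T]$, such that $\mathcal E(0,\Omega)>0$ and
$$\mathcal E(t,\Omega\cap\{|x|<2\})\ge(1-\epsilon)\,\mathcal E(0,\Omega)\qquad(0\le t\le T).$$
\end{proposition}

\begin{proposition}\label{approx}
Fix such a solution. For all large $\lambda\in2\pi\mathbb N$, equation \eqref{scaled} has a real strong solution on $[0,T]$ such that, uniformly in $t$ and $\lambda$,
$$\|U\|_{L^2\cap L^\infty}+\Big\|\nabla_{t,x}U-\lambda\sum_j\nu_j(1,-\omega_j)\,\partial_\theta v_j(t,x,\lambda\varphi_j)\Big\|_{L^2}\le C .$$
\end{proposition}

Indeed, let $u=\lambda^{1/4}U$. By Proposition \ref{approx},
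$$\lambda^{-5/2}e(u)=\frac12\sum_{i,j}\nu_i\nu_j(1+\omega_i\cdot\omega_j)\,\partial_\theta v_i(t,x,\lambda\varphi_i)\,\partial_\theta v_j(t,x,\lambda\varphi_j)+O_{L^1}(\lambda^{-1}).$$
The terms with $\omega_i=-\omega_j$ vanish. In the other terms with $i\ne j$, every Fourier mode oscillates in $x$. The Riemann--Lebesgue lemma then gives
$$\lambda^{-5/2}\int_Oe(u)(t,x)\,dx\longrightarrow\mathcal E(t,O),$$
uniformly on $[0,T]$. Using Proposition \ref{exchange} with $\epsilon/3$, we obtain \eqref{trap} with $\epsilon/2$ for large $\lambda$, and $E(u;0)\to\infty$.

For \eqref{nlw}, the solution on $[0,T]$ depends continuously on its data in the energy space \cite{BLP,BSS}. So we may replace the data by nearby data in $C_c^\infty(\Omega)$. This proves Theorem \ref{main}.

\section{Proof of the energy exchange (Proposition \ref{exchange})}

The parameters are chosen in the following order: the size $\delta$ of the seeds, the thickness $\eta$ of the pump, the frequency ratio $\nu$, and finally $N$ and the pump directions.

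\subsection{The four-wave system and the limit pulses}

For $A\in\mathbb C^4$ consider
\begin{equation}\label{four}
A_j'=\mathcal F_j(A)=\frac{15i}{\alpha_j}\Big[\big(2|A|^2-|A_j|^2\big)A_j+2R_j\Big],
\end{equation}
where
$$R_1=\bar A_2A_3A_4,\qquad R_2=\bar A_1A_3A_4,\qquad R_3=A_1A_2\bar A_4,\qquad R_4=A_1A_2\bar A_3 .$$
Let $I_j=\alpha_j|A_j|^2$ and $\Phi=\arg(A_1A_2\bar A_3\bar A_4)$. Then
\begin{equation}\label{actions}
I_1'=I_2'=-I_3'=-I_4'=4\sqrt{I_1I_2I_3I_4}\,\sin\Phi .
\end{equation}
In particular $\sum I_j$ is conserved, and \eqref{four} has a smooth global flow $\Psi_\sigma$. If two components vanish initially, they vanish for all time. We use the same flow for the indices $5,6,7,8$.

\begin{lemma}\label{ode}
Define $\Phi_*$ by $\cos\Phi_*=-17/30$ and $\sin\Phi_*<0$. For each $\delta\in(0,1)$ there is $\sigma>0$ such that $\Psi_\sigma$ maps every point with $I=(1,1,\delta,\delta)$ and $\Phi=\Phi_*$ to a point with $I=(\delta,\delta,1,1)$.
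\end{lemma}

\begin{proof}
By \eqref{actions}, the relations $I_1=I_2=p$, $I_3=I_4=q$ and $p+q=1+\delta$ persist. Moreover
$$(\arg A_j)'=\frac{30|A|^2}{\alpha_j}-\frac{15I_j}{\alpha_j^2}+\frac{2pq}{I_j}\cos\Phi,\qquad\text{so}\qquad\Phi'=(q-p)\Big(\frac{34}{15}+4\cos\Phi\Big).$$
Hence $\Phi$ remains equal to $\Phi_*$, and $(\log(q/p))'=4(1+\delta)|\sin\Phi_*|$. We take for $\sigma$ the time at which $q/p=1/\delta$.
\end{proof}

Let $\mathcal C=\{|Y|\le\rho,\ |z|\le\rho\}$. Choose a smooth real function $\chi(Y,z)$, supported in $2\mathcal C$ and equal to $1$ on $\mathcal C$, with $\int\chi^2\le(1+\epsilon/4)|\mathcal C|$.

We define complex amplitudes $B_j$ on $\Gamma_j$, $j\le8$, by three rules.
\begin{itemize}
\item On $\Gamma_{n,j}$, away from $s=s_n$, we have $(2L_j+a)B_j=0$.
\item On the mirrors, $B_{j^*}=-B_j$.
\item Across $s=s_n$, the vector $(B_j)_{j\in J_n}$ on the tubes of the $n$-th collision is replaced by its image under $\Psi_\sigma$.
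\end{itemize}
The last rule respects the supports, by Lemma \ref{tubes}(iii). We choose the data at $t=0$ so that, just before $s=s_n$,
\begin{align*}
B_j&=\alpha_j^{-1/2}\chi(Y_{0,j},z)&&\text{on }\Gamma_{0,j},\quad j=1,2,\\
B_j&=(\delta/\alpha_j)^{1/2}e^{i\beta_n}\chi(Y_{n,j},z)&&\text{on }\Gamma_{n,j},\quad j\in J_n\text{ outgoing}.
\end{align*}
The second line describes the seeds. The $B_j$ are smooth on each side of the collisions.

The phases $\beta_n$ are chosen by induction. At $s=s_n$ we have $Y_{n,j}=y$ for all $j\in J_n$. Suppose that the two incoming amplitudes are constant on $\mathcal C$, with $I_j=1$. Choose $\beta_n$ so that $\Phi=\Phi_*$ there. By Lemma \ref{ode}, after the collision the two outgoing amplitudes are constant on $\mathcal C$, with $I_j=1$. They travel to the mirrors and back in the region where $a=0$, and reflection preserves $|Y|$ and $z$. So the hypothesis holds again at $s=s_{n+1}$.

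Consequently, at each time and at each height $|z|\le\rho$, there are two discs of radius $\rho$ in $\{|x|<2\}$ on which $I_j=1$, possibly folded at a mirror. One has $\alpha_j=3$ and the other has $\alpha_j=5$. Hence
\begin{equation}\label{Blow}
\sum_{j\le8}\alpha_j^2\int_{|x|<2}|B_j(t,x)|^2dx\ge8|\mathcal C|\qquad(0\le t\le T).
\end{equation}
The damping reduces $|B_j|^2$ on a seed by a factor of at most $e^{(T+1)\sup a}$. We can therefore fix $\delta$ so small that
\begin{equation}\label{Bup}
\sum_{j\le8}\alpha_j^2\int_\Omega|B_j(0,x)|^2dx\le8(1+\epsilon/2)|\mathcal C| .
\end{equation}
This also fixes $\sigma$.

\subsection{The profiles}

We now show that these instantaneous collisions are limits of solutions of \eqref{profile}.

\medskip\noindent\textbf{The initial data.}
Let $g$ be the square of a real function in $C_c^\infty(-1,1)$, with $\int g=\sigma$. For $0<\eta\le\rho$ put
$$g_n(s)=\eta^{-1}g\big((s-s_n)/\eta\big).$$
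Let $\chi_1(y)$ be a cutoff equal to $1$ for $|y|\le r_0$ and supported in $|y|\le2r_0$. Let $\iota(t,x)$ solve
$$(\partial_t-\partial_z+a)\iota=0,\qquad \iota|_{z=0}=\chi_1(y)^2\sum_ng_n(t).$$
It has a smooth real square root, which we denote by $\sqrt\iota$, and $\iota=g_n(s)$ on $\Gamma_{n,j}$.

On $\Gamma_{n,j}$ define
$$M=n\int_\R g_0^2+\int_{-\infty}^sg_n^2 .$$
Then $L_jM=\iota^2$, and the two values of $M$ at a mirror agree. For $j\le8$ we write
\begin{equation}\label{gauge}
v_j=\sum_{l\text{ odd}}b_{j,l}(t,x)\exp\Big(il\theta_j+\frac{15i\nu M}{2\alpha_jl}\Big),\qquad b_{j,-l}=\overline{b_{j,l}} .
\end{equation}
At $t=0$ we take
$$b_{j,1}=B_j,\quad b_{j,l}=0\ \ (l\ge3)\quad\text{for }j\le8,\qquad\quad v_j=\sqrt{2\nu/N}\,\sqrt\iota\,\cos\theta_j\quad\text{for }j>8 .$$
Let $v=\sum_{j\le8}v_j$ and $S=\sum_{j>8}v_j$. We work on an interval $[0,t_*]\subset[0,T]$ on which the solution exists and
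\begin{equation}\label{boot}
\|v_j\|_{\mathcal A}\le K\quad(j\le8),\qquad\quad\|v_j\|_{\mathcal A}\le K_1N^{-1/2}\quad(j>8).
\end{equation}
Here $K_1=2\sup_x(2\nu\,\iota(0,x))^{1/2}$. The constant $K$ is fixed below, independently of $\eta$, $\nu$ and $N$.

\medskip\noindent\textbf{The pump.}
In this step $\eta$ and $\nu$ are fixed, and constants may depend on them but not on $N$. Regard functions on $\TT$ as random variables. Then $v$ and the $v_j$, $j>8$, are independent and symmetrically distributed. Hence
\begin{equation}\label{moments}
\langle S^2\rangle=\sum_{j>8}\langle v_j^2\rangle=O(1),\qquad\langle S^4\rangle=3\langle S^2\rangle^2+O(N^{-1}).
\end{equation}
For $j>8$, the moments of order $2$ and $4$ of $X_j=U_0-v_j$ are likewise $O(1)$. Thus
$$\EE_j(U_0^5)=5\langle X_j^4\rangle v_j+10\langle X_j^2\rangle v_j^3+v_j^5=5\langle X_j^4\rangle v_j+O_{\mathcal A}(N^{-3/2}).$$
The coefficient $\langle X_j^4\rangle$ is real and independent of $\theta$. In \eqref{profile} it therefore only rotates the Fourier coefficients of $v_j$. Their moduli are transported by $2L_j+a$, up to an error $O(N^{-3/2})$ in $\ell^1$.

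For large $N$ this improves the second bound in \eqref{boot}. It also shows that $N\langle v_j^2\rangle\to\nu\iota$, uniformly in $j$, $t$ and $x$, as $N\to\infty$ and the pump directions tend to $(0,0,-1)$.

For $j\le8$ we have
$$\EE_j(U_0^5)=\EE_j\big(v^5+10\langle S^2\rangle v^3+5\langle S^4\rangle v\big).$$
By \eqref{moments}, if $N$ is large and the pump directions are close enough to the vertical, depending on $\eta$, $\nu$ and $K$, then
\begin{equation}\label{signal}
\big\|\alpha_j(2L_j+a)\partial_\theta v_j+15\nu\iota^2v_j+10\,\iota\,\EE_j(v^3)\big\|_{\mathcal A}\le C_K\nu^{-1}\qquad(j\le8).
\end{equation}
The constant $C_K$ depends only on $K$. Among these directions we choose some that satisfy Lemma \ref{dioph}.

\medskip\noindent\textbf{The harmonics.}
The substitution \eqref{gauge} removes the large term in \eqref{signal}. We get
\begin{equation}\label{beq}
(L_j+\tfrac a2)\,b_{j,l}=\iota\,\mathcal N_{j,l}(b)+O_{\ell^1}(C_K\nu^{-1}),\qquad\mathcal N_{j,l}(b)=\frac{5i}{\alpha_jl}\,e^{-15i\nu M/(2\alpha_jl)}\,(v^3)_{l\e_j},
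\end{equation}
with $b_{j^*,l}=-b_{j,l}$ on the mirrors. The map $\mathcal N$ is Lipschitz on bounded sets of $\ell^1$, uniformly in all the parameters. At a point of $\Gamma_{n,j}$ where $\iota\ne0$, all the active indices $i\le8$ belong to the $n$-th collision, so they share the same $M$.

Suppose that $b$ has only first harmonics, $b_{j,1}=A_j$. The pure modes of $v^3$ are then $\pm\e_j$ and $\pm3\e_j$. Since $\alpha_1^{-1}+\alpha_2^{-1}=\alpha_3^{-1}+\alpha_4^{-1}$, the factors containing $M$ cancel in the first harmonic. Expanding the cube gives
\begin{equation}\label{N13}
\mathcal N_{j,1}=\mathcal F_j(A),\qquad\mathcal N_{j,3}=\frac{5i}{3\alpha_j}A_j^3\,e^{20i\nu M/\alpha_j},\qquad\mathcal N_{j,l}=0\quad(l\ge5).
\end{equation}

\medskip\noindent\textbf{The comparison with the limit pulses.}
Use $(s,y,z)$ as coordinates. On $\Gamma_{n,j}$ let $A_j=B_j$ for $|s-s_n|>\eta$. For $|s-s_n|\le\eta$, let $A_j$ be the $j$-th component of
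\begin{equation}\label{layer}
\Psi_{G_n(s)}\big(B(s_n-0,y,z)\big),\qquad G_n(s)=\int_{-\infty}^sg_n .
\end{equation}
Set $A_j=0$ outside $\Gamma_j$. Let $\tilde b$ have first harmonics $A_j$ and no others. It is bounded independently of $\eta$, and we fix $K\ge2\sup|A_j|+2$.

We claim that $\tilde b$ solves the integral form of \eqref{beq}, along the lines of the tubes, up to an error $C\eta+o(1)$. Here $C$ is independent of $\eta$, $\nu$ and $N$, and $o(1)\to0$ as $\nu\to\infty$ with $\eta$ fixed.

The function \eqref{layer} is Lipschitz in $y$, uniformly in $\eta$, and its $i$-th component vanishes outside the section $s=s_n$ of $\Gamma_{n,i}$. So in the layer $|s-s_n|\le\eta$ it differs from $A$ by $O(\eta)$. Along a line of $\Gamma_{n,j}$, the function $A_j$ has jumps $O(\eta)$ at $s=s_n\pm\eta$. Between them it satisfies $L_jA_j=g_n\mathcal F_j(A)+O(1)$. This proves the claim for $l=1$.

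By \eqref{N13}, the only other terms are the integrals
$$\int^s g_n\,A_j^3\,e^{20i\nu M/\alpha_j}\,ds'$$
along the lines. The region where $g_n\le2\kappa$ contributes $O(\kappa)$. Where $g_n\ge\kappa$ we have $\partial_sM\ge\kappa^2$. After inserting a smooth cutoff to this region, an integration by parts gives $O_{\kappa,\eta}(\nu^{-1})$. Since $\kappa>0$ is arbitrary, the claim follows.

Let $d(s)$ be the supremum of $\sum_l|b_{j,l}-\tilde b_{j,l}|$ over $j\le8$ and over all points with $0\le t\le t_*$ and $t+z\le s$. Along the lines of these tubes $z$ is constant, so $ds=dt$. Since $a\ge0$, we obtain
$$d(s)\le C\eta+o(1)+C_K\int_{-\infty}^s\sum_ng_n(s')\,d(s')\,ds' .$$
We have $\sum_n\int g_n=(T/2+1)\sigma$, which does not depend on $\eta$. Gronwall's lemma gives
\begin{equation}\label{close}
\sup_s d(s)\le C\eta+o(1).
\end{equation}
For small $\eta$ and large $\nu$ this improves the first bound in \eqref{boot}. By continuity, the solution exists and satisfies \eqref{close} on all of $[0,T]$. By local existence it extends slightly beyond both ends.

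\medskip\noindent\textbf{The energy.}
At a fixed time, $A=B$ outside a set of measure $O(\eta)$. Also $\langle(\partial_\theta v_j)^2\rangle\ge2|b_{j,1}|^2$. From \eqref{Blow} and \eqref{close},
$$\mathcal E(t,\Omega\cap\{|x|<2\})\ge2\nu^2\big(8|\mathcal C|-C\eta-o(1)\big).$$
From \eqref{Bup},
$$\mathcal E(0,\Omega)\le16\nu^2(1+\epsilon/2)|\mathcal C|+\nu\int_\Omega\iota(0,x)\,dx .$$
The last term is the energy of the pump, and it is $o(\nu^2)$. Taking $\eta$ small and then $\nu$ large ends the proof of Proposition \ref{exchange}.

\section{Proof of the approximation (Proposition \ref{approx})}

The linearization of \eqref{scaled} has a potential of size $\lambda$. At frequencies of order $\lambda$ this causes only bounded growth, but at low frequencies the energy estimate loses a factor $e^{C\lambda^{1/2}}$. We first solve the equation up to a high power of $\lambda^{-1}$. We then use the fact that all the time frequencies are close to \emph{odd} multiples of $\lambda$ to reduce the error to $e^{-c\lambda^{3/5}}$. In this section, constants may depend on everything except $\lambda$.

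\subsection{The correctors}

For a smooth function $f(t,x)$,
$$P\big(fe^{i\lambda k\cdot\varphi}\big)=e^{i\lambda k\cdot\varphi}\big(-\lambda^2Q(k)+i\lambda\mathcal T_k+P\big)f,\qquad\mathcal T_k=2\tau_k\partial_t+2\xi_k\cdot\nabla+a\tau_k .$$
The series $\sum_r\lambda^{-r}U_r(t,x,\lambda\varphi)$ thus solves the equation in \eqref{scaled} formally if
\begin{equation}\label{hier}
-Q(k)U_{r+1,k}+i\mathcal T_kU_{r,k}+PU_{r-1,k}+\Big(\sum_{r_1+\dots+r_5=r}U_{r_1}\cdots U_{r_5}\Big)_k=0
\end{equation}
for all $k$ and all $r\ge0$, where $U_{-1}=0$. For $r=0$ and pure $k$, this is \eqref{profile}. We construct by induction smooth real functions $U_r$, with only odd modes and with property (S).

Suppose that $U_0,\dots,U_r$ are known. For non-pure $k$, equation \eqref{hier} defines $U_{r+1,k}$. Indeed the known terms have property (S), so they vanish unless $k$ is admissible. By Lemma \ref{dioph}, division by $Q(k)$ then preserves smoothness on $\TT$.

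The pure part $\sum_jw_j(t,x,\theta_j)$ of $U_{r+1}$ is determined by \eqref{hier} at the next order:
$$\nu_j(2L_j+a)\partial_\theta w_j+\EE_j\Big(5U_0^4\sum_iw_i\Big)=\EE_jH ,$$
where $H$ is known and has property (S). On the mirror at $\omega_j$, only $j$ and $j^*$ are active. Since $\lambda\in2\pi\mathbb N$, we have $\lambda\varphi_j=\lambda\varphi_{j^*}$ modulo $2\pi$ there. We impose $U_{r+1}=0$ on the mirror for $\theta_j=\theta_{j^*}$. This prescribes $w_{j^*}+w_j$ as a known function with odd harmonics, supported in $\Gamma_{j^*}$. With zero data at $t=0$, this linear system is solved on the whole time interval as in Section 3.

Let $W=\sum_{r\le31}\lambda^{-r}U_r(t,x,\lambda\varphi)$. It vanishes on $\partial\Omega$, and its support in $x$ lies in a fixed compact set. Grouping the modes according to $\tau_k$, we have on a neighbourhood of $[0,T]$
\begin{equation}\label{W}
W=\sum_{l\text{ odd}}W_l(t,x)e^{il\lambda t},\qquad PW+\lambda W^5=\lambda^{-30}\sum_{l\text{ odd}}H_l(t,x)e^{il\lambda t},
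\end{equation}
where, for all $i$, $\beta$ and $p$,
\begin{equation}\label{Wbounds}
|\partial_t^i\partial_x^\beta W_l|+|\partial_t^i\partial_x^\beta H_l|\le C_{i\beta p}\,\lambda^{|\beta|}\,|l|^{-p}.
\end{equation}
The function $W$ satisfies the estimate of Proposition \ref{approx}. It remains to find an exact solution close to $W$.

\subsection{An exponentially small error}

Let $h=\lambda^{-2/5}$ and
$$w(\tau)=\exp\Big(h\operatorname{dist}\big(\tau,\lambda(2\Z+1)\big)+\lambda^{-2}|\tau|\Big).$$
For a function of $t\in\R$ with values in a space $X$ of functions on $\Omega$, put
$$\|f\|_{X,\kappa}=\int_\R w(\tau)^\kappa\,\|\hat f(\tau)\|_X\,d\tau\qquad(\kappa=0,1,2).$$
These norms dominate $\sup_t\|f(t)\|_X$. A sum of five odd integers is odd, so
\begin{equation}\label{submult}
w(\tau_0+\tau_1+\dots+\tau_5)\le e^{2h|\tau_0|}\,w(\tau_1)\cdots w(\tau_5).
\end{equation}
Hence the norm $\|\cdot\|_{L^2,\kappa}$ of a product of five functions is bounded by the norm $\|\cdot\|_{L^2,\kappa}$ of one factor times the norms $\|\cdot\|_{L^\infty,\kappa}$ of the others.

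\medskip\noindent\textbf{Regularization in time.}
Let $G$ be a real even polynomial times a Gaussian, with $\hat G(\tau)=1+O(\tau^{100})$ at $0$. Let $\mathcal S$ be convolution in $t$ with $h^{-1}G(t/h)$. Take cutoffs $\phi_1(t)$ and $\phi_2(t)$, supported where \eqref{W} holds, with $\phi_1=1$ near $[0,T]$ and $\phi_2=1$ near the support of $\phi_1$. For fixed $\mu\in\R$ define
$$\widetilde W=\sum_{l\text{ odd},\ |l|\le\lambda}\mathcal S(\phi_2W_l)\,e^{il\lambda t},\qquad\psi_\mu=\frac{\mathcal S(\phi_1e^{\mu t})}{\int G(t)e^{-\mu ht}dt}.$$
The Gaussian decay of $G$ and $\hat G$ gives
\begin{equation}\label{psi}
\|\psi_\mu-e^{\mu t}\|_{C^1[0,T]}\le C_\mu e^{-c\lambda^{4/5}},\qquad\int e^{4h|\tau|}\,|\hat\psi_\mu(\tau)|\,d\tau\le C_\mu .
\end{equation}
For odd $|l|\le\lambda$ we have $w(l\lambda+\tau)\le e^{1+2h|\tau|}$, and $e^{4h|\tau|}\hat G(h\tau)$ is bounded. So \eqref{Wbounds} gives
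\begin{equation}\label{Wt}
\|\widetilde W\|_{L^2\cap L^\infty,2}\le C_1,\qquad\|P\widetilde W\|_{L^2,2}\le C\lambda^2 .
\end{equation}
On the other hand, $h^{100}=\lambda^{-40}$. Thus $\widetilde W-\phi_2W$ and its derivatives up to order two are $O(\lambda^{-38})$ in the norm $\|\cdot\|_{L^2\cap L^\infty,0}$. Likewise, the Fourier transform of $\psi_\mu-\phi_1e^{\mu t}$ is $O(\lambda^{-40})$ in $L^1$.

Let $\gamma$ be a large constant, depending only on $C_1$, and put
$$f=\psi_{-\gamma}\,(P\widetilde W+\lambda\widetilde W^5).$$
By \eqref{W} and the last two estimates, $\|f\|_{L^2,0}\le C\lambda^{-30}$. By \eqref{submult}--\eqref{Wt}, $\|f\|_{L^2,2}\le C\lambda^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{f}
\|f\|_{L^2,1}\le C\lambda^{-14}.
\end{equation}

\medskip\noindent\textbf{The equation without its low frequencies.}
Let $P_\gamma=e^{-\gamma t}Pe^{\gamma t}$, and let $\Pi$ be the projection onto the time frequencies $\lambda/2\le|\tau|\le\lambda^3$. At frequency $\tau$, the operator $P_\gamma$ is
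$$P_\gamma(\tau)=-\Delta+m+(\gamma+i\tau)^2+a(\gamma+i\tau).$$
It is invertible from $H^2\cap H_0^1$ to $L^2$, by the Lax--Milgram lemma and elliptic regularity. Since $a\ge0$,
$$|\operatorname{Im}(P_\gamma(\tau)\zeta,\zeta)|\ge2\gamma|\tau|\,\|\zeta\|_{L^2}^2 .$$
Therefore $\zeta=-P_\gamma^{-1}\Pi F$ satisfies
\begin{equation}\label{resolvent}
\|\zeta\|_{L^2,1}\le(\gamma\lambda)^{-1}\|F\|_{L^2,1},\qquad\|\zeta\|_{L^\infty,1}\le C\|\zeta\|_{H^2,1}\le C\lambda^3\|F\|_{L^2,1}.
\end{equation}
With this $\zeta$, we solve for real $F$ the equation
\begin{equation}\label{fixed}
F=f+5\lambda\widetilde W^4\zeta+\lambda\sum_{k=2}^5\binom5k\psi_{(k-1)\gamma}\,\widetilde W^{5-k}\zeta^k
\end{equation}
in the ball $\|F\|_{L^2,1}\le\lambda^{-10}$. By \eqref{submult}, \eqref{Wt} and \eqref{resolvent}, the linear term has norm at most $5C_1^4/\gamma$, and we fix $\gamma=20C_1^4$. On the ball, the last sum has Lipschitz constant $O(\lambda^{-7})$. In view of \eqref{f}, the contraction principle gives a solution for large $\lambda$.

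Put $Z=\widetilde W+e^{\gamma t}\zeta$. By \eqref{resolvent} and the definition of $\Pi$,
\begin{equation}\label{ZW}
\|Z-W\|_{C^1([0,T];\,H^1\cap L^\infty)}\le C\lambda^{-7}.
\end{equation}
By \eqref{fixed} and \eqref{psi}, in $C^1([0,T];L^2)$ we have
$$PZ+\lambda Z^5=e^{\gamma t}(1-\Pi)F+O(e^{-c\lambda^{4/5}}).$$
On the frequencies kept by $1-\Pi$ we have $w(\tau)\ge(1+|\tau|)\exp(\lambda^{3/5}/3)$ for large $\lambda$. Hence
\begin{equation}\label{expsmall}
\|PZ+\lambda Z^5\|_{C^1([0,T];L^2)}\le C\exp(-\lambda^{3/5}/3).
\end{equation}

\subsection{The exact solution}

The map $U\mapsto U^5$ is locally Lipschitz from $H^2\cap H_0^1$ to $H_0^1$. So \eqref{scaled} has a local strong solution $U$ with the same Cauchy data as $Z$ at $t=0$, and it continues as long as $(U,\partial_tU)$ is bounded in $H^2\times H^1$.

Let $q=U-Z$, and work on an interval $[0,t_*]$ on which $|q|\le1$. There
$$Pq=-\lambda\big((Z+q)^5-Z^5\big)-(PZ+\lambda Z^5),\qquad|Z|\le C,\qquad|\partial_tZ|\le C\lambda .$$
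Let $\mathcal H(q)^2=\|\nabla_{t,x}q\|_{L^2}^2+\lambda\|q\|_{L^2}^2$. The energy estimates for $q$ and for $\partial_tq$, together with \eqref{expsmall}, give
\begin{align*}
\partial_t\mathcal H(q)&\le C\lambda^{1/2}\mathcal H(q)+Ce^{-\lambda^{3/5}/3},\\
\partial_t\mathcal H(\partial_tq)&\le C\lambda^{1/2}\mathcal H(\partial_tq)+C\lambda^2\|q\|_{L^2}+Ce^{-\lambda^{3/5}/3}.
\end{align*}
Both quantities are $O(e^{-\lambda^{3/5}/3})$ at $t=0$. By Gronwall's lemma and elliptic regularity,
$$\|q\|_{H^2}+\|\partial_tq\|_{H^1}\le C\lambda^C\exp\big(CT\lambda^{1/2}-\lambda^{3/5}/3\big).$$
The right side tends to zero, and $H^2\subset L^\infty$. So for large $\lambda$ the solution exists on $[0,T]$ and satisfies this bound there. With \eqref{ZW}, this ends the proof of Proposition \ref{approx}.

\section{Proof of the failure of the uniform estimates (Corollary \ref{cor})}

For (i), apply the estimate to the solutions of Theorem \ref{main} with $\epsilon=1/2$. Divide by $E(u)$ and let $E(u)\to\infty$ with $T$ fixed. This gives $C(T)\ge T/2$ for every $T$, which contradicts $C(T)=o(T)$. Estimate \eqref{mor} is a special case.

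For (ii), take a smooth $a\ge0$ that vanishes for $|x|\le2$ and equals $1$ outside a larger ball. By Lemma \ref{obstacle}, every ray reaches $\{a=1\}$ within a fixed time, so the geometric control condition holds. The energy is non-increasing, hence the supremum is at most $1$. For every $\epsilon>0$, Theorem \ref{main} gives a solution with
$$E(u;T)\ge E_{loc}(u;T)\ge(1-\epsilon)E(u;0).$$
The supremum therefore equals $1$.

\end{document}
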